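\documentclass[11pt]{article}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\pr}{\mathbf{\Delta}}
\newcommand{\prb}{\overline{\mathbf{\Delta}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gb}{\overline{\mathcal{G}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\RGet}{\mathrm{R}\Gamma_{\text{\'et}}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
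\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conv}{Conventions}

\title{\bfseries\large $F$-SMOOTHNESS OF VALUATION RINGS AND $T(1)$-LOCAL $\TC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every valuation ring is $F$-smooth in the sense of Bhatt and Mathew. The proof bounds the cofiber of $v_1$ on the Nygaard filtration, by moving cohomology classes along field extensions of prime degree until they reach a perfectoid ring. Together with the Thomason filtration on $T(1)$-local $\TC$, the bound gives the Beilinson--Lichtenbaum comparison and Gersten injectivity with $\Z/p^r$-coefficients for all henselian valuation rings of mixed characteristic.
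\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We show that valuation rings of mixed characteristic have the prismatic cohomology that one expects of regular rings, and deduce that $T(1)$-localization is injective on the mod $p^r$ K-groups of the henselian ones.

\subsection{Motivation}

Henselian valuation rings are the points of the cdh topology, so many questions about K-theory and motivic cohomology of singular schemes reduce to them. Local uniformization predicts that a valuation ring is a filtered colimit of regular rings. Zariski proved this in residue characteristic zero \cite{Zar}. In residue characteristic $p$, one instead tries to prove its cohomological consequences directly, as Gabber and Ramero did for the cotangent complex \cite[Ch.~6]{GR}.

For prismatic cohomology, the relevant consequence was formulated by Bhatt and Mathew \cite{BM23}. A $p$-quasisyntomic ring $A$ is \emph{$F$-smooth} if, for every $i\in\Z$,
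\begin{itemize}
\item[(F1)] the fiber of the divided Frobenius $\varphi_i\colon\N^i\pr_A\to\prb_A\{i\}$ has $p$-complete Tor-amplitude in degrees $\geq i+2$, and
\item[(F2)] the Nygaard filtration on $\pr_A\{i\}$ is complete.
\end{itemize}
They prove that regular rings are $F$-smooth, and that for a $p$-torsion free $F$-smooth ring, syntomic cohomology agrees in low degrees with the \'etale cohomology of the generic fiber.

Valuation rings have been expected to be $F$-smooth. In characteristic $p$ this follows from theorems of Gabber--Ramero and Gabber, see \cite{KST,KM} and \cite[\S4]{BM23}. Bouis proved it for valuation rings that extend a perfectoid valuation ring \cite{Bou23}. The general mixed characteristic case, or the resulting comparison for syntomic cohomology, has since served as a hypothesis in work on motivic cohomology \cite{BEM,Bou24}. We know of no earlier proof of it.

Our point of departure is Kim's description of $T(1)$-local $\TC$ \cite{Kim}. On prismatic cohomology, $T(1)$-localization inverts a distinguished generator $d$. The Nygaard filtration then becomes constant, and the Frobenius fixed points can be computed on perfectoid covers, where they give \'etale cohomology of the generic fiber. This part of the theory is the same for singular and for regular rings. Regularity must therefore be visible in the cofiber of $d$ on the Nygaard filtration. Modulo $p$, the role of $d$ is played by a canonical class $v_1$. We show that, for valuation rings, the low degree cohomology of the cofiber of $v_1$ is also detected on a perfectoid cover, where it vanishes.

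\subsection{Main results}

\begin{theorem}[Theorem \ref{th:Fsmooth}]\label{th:intro1}
Every valuation ring is $F$-smooth, for every prime $p$.
\end{theorem}

There is no restriction on the rank, the ramification, the defect or the residue field. The bound behind Theorem \ref{th:intro1} combines with the filtration of \cite{Kim} to give two further results.

\begin{theorem}[Theorem \ref{th:BL}]\label{th:intro2}
Let $V$ be a henselian valuation ring of mixed characteristic $(0,p)$. For $i\geq0$ and $r\geq1$, the \'etale comparison map
\[
H^j\big(\Z/p^r(i)(V)\big)\longrightarrow H^j_{\text{\'et}}\big(V[1/p],\mu_{p^r}^{\otimes i}\big)
\]
is bijective for $j<i$ and injective for $j=i$.
\end{theorem}

\begin{theorem}[Theorem \ref{th:Gersten}]\label{th:intro3}
For $V$ and $r$ as above and all $m\geq0$, the maps
\[
\K_m(V;\Z/p^r)\to\pi_m\big(L_{T(1)}\K(V)/p^r\big)\qquad\text{and}\qquad \K_m(V;\Z/p^r)\to\K_m(\Frac V;\Z/p^r)
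\]
are injective.
\end{theorem}

\begin{remark}
Gersten injectivity for valuation rings containing a field is due to Kelly and Morrow \cite{KM}. Over a perfectoid base, Theorem \ref{th:intro2} and the Gersten injectivity of Theorem \ref{th:intro3} are due to Bouis \cite{Bou23}. We make no claim about Gersten injectivity with integral coefficients or for non-henselian rings.
\end{remark}

The argument runs as follows. In \ref{subsec:reduced} we introduce the complexes
\[
\G^{i,n}(A)=\cofib\big(v_1\colon\N^{\geq i-p}\pr_A\{n-p+1\}/p\to\N^{\geq i}\pr_A\{n\}/p\big).
\]
All three theorems follow from the vanishing of $H^j(\G^{i,n}(V))$ for $j\leq i-p$, which we prove by induction on $i$ for all valuation rings at once. A class in this group dies over the algebraic closure. It is therefore enough to show that it survives each extension $V\subset W$ in a suitable tower of extensions of prime degree. Such a $W$ is a union of monogenic $V$-algebras (Appendix \ref{app}). These algebras are singular, and the induction hypothesis does not apply to them. However, their presentations assemble into an ind-polynomial $V$-algebra $P$ with an ind-principal ideal whose quotient is $W$. In \ref{subsec:ind} we show that the difference between $\G^{i,n}(P)\otimes_PW$ and $\G^{i,n}(W)$ is built from finitely many pieces. Each piece involves only $W$ itself and the index $i-1$, and this closes the induction.

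Several ingredients are borrowed. Approximation by monogenic algebras is the method of \cite[\S6.3]{GR}, and is also used in Gabber's appendix to \cite{KST}. Bhatt and Mathew treat regular rings by filtering along a divisor, and Proposition \ref{prop:key} is a version of that idea for an ideal which is not finitely generated. The $v_1$-Bockstein argument in \ref{subsec:T1} is also theirs. Reduction modulo $(p,v_1)$ is studied systematically in \cite[Ch.~6]{Bha}.

\begin{conv}
We fix a prime $p$. Complexes are indexed cohomologically, and tensor products and quotients $X/x$ of complexes are derived. A ring is \emph{admissible} if it is $p$-torsion free and $p$-quasisyntomic. We write $\OO$ for the ring of integers of $\mathbb{C}_p$, and $\OO^\bullet$ for the $p$-completed \v{C}ech nerve of $\Z_p\to\OO$. Let $\Q$ be the category of $p$-torsion free quasiregular semiperfectoid rings that admit an $\OO$-algebra structure. Every admissible ring has a quasisyntomic cover whose $p$-completed \v{C}ech nerve lies in $\Q$ \cite[\S4]{BMS}. We often use that totalizations of complexes which are uniformly bounded below commute with filtered colimits and direct sums.
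\end{conv}

\section{Prismatic cohomology complexes modulo $v_1$}

This section involves no valuation theory. In \ref{subsec:reduced} we define two bigraded algebras $\G$ and $\Gb$ and prove a K\"unneth formula. In \ref{subsec:line} we compute them for the affine line. In \ref{subsec:ind} we obtain the injectivity criterion that drives the induction (Corollary \ref{cor:inj}).

\subsection{The reduced Nygaard filtration}\label{subsec:reduced}

Let $(A_{\inf},(d))$ be the perfect prism of $\OO$ and put $\xi=\varphi^{-1}(d)$, so that $d\equiv\xi^p$ modulo $p$. We use the following facts from \cite[\S\S4--5]{BL} and \cite[Th.~6.3, 12.2, 15.3]{BS}.
\begin{itemize}
\item[(P1)] The complexes $\N^{\geq i}\pr_A\{n\}$ and $\prb_A\{n\}$ depend only on the $p$-completion of $A$ and satisfy quasisyntomic descent. The graded piece $\N^i\pr_A$ does not depend on $n$. The functors $\N^i\pr_A/p$ and $\prb_A\{n\}/p$ take values in $A$-modules, and they commute with sifted colimits of animated rings and with \'etale base change.
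\item[(P2)] For $S\in\Q$, all these complexes are discrete and $p$-torsion free, and $\N^0\pr_S=S$. The ring $\pr_S$ is a prism with ideal $I=(d)$, and $\N^{\geq i}\pr_S=\varphi^{-1}(I^i)$. The map $\varphi_i$ identifies $\N^i\pr_S/p$ with the $i$-th step of the conjugate filtration of $\prb_S\{i\}/p$. This filtration is increasing and exhaustive.
\item[(P3)] For a polynomial $\OO$-algebra $A$, the cofiber of $\xi\colon\N^{\geq i-1}\pr_A\to\N^{\geq i}\pr_A$ is the $p$-completion of $\Omega^{\geq i}_{A/\OO}$, naturally and multiplicatively. After trivializing the twist, $\prb_{\OO[f]}/p$ is free over $(\OO/p)[f]$ on $1$ and the $I$-adic Bockstein $\beta(f)$.
\end{itemize}

\begin{construction}\label{con:G}
For $S\in\Q$, consider the bigraded ring
\[
\N(S)=\bigoplus_{i,n\in\Z}\N^{\geq i}\pr_S\{n\}/p,
\]
where $\N^{\geq i}\pr_S=\pr_S$ for $i\leq0$. Let $t$ be the element $1$ placed in bidegree $(-1,0)$. Multiplication by $t$ gives the inclusions of the filtration.

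Modulo $p$, the isomorphism $\varphi^*\pr_S\{1\}\cong I^{-1}\pr_S\{1\}$ becomes an isomorphism $\pr_S\{p-1\}/p\cong I^{-1}/p$. Let $v_1$ correspond to $1\in I^{-1}$, as in \cite{BM23}. This element is natural in $S$, is fixed by Frobenius, and generates $I\pr_S\{p-1\}/p$. Since $d\equiv\xi^p$, we may and do place it in bidegree $(p,p-1)$. Its image $\theta\in\N^p\pr_S/p$ has the property that $\varphi_p(\theta)$ is a unit. By (P2), multiplication by $\theta$ is then identified with an inclusion between steps of the conjugate filtration. Hence both $(t,v_1)$ and $(v_1,t)$ are regular sequences. We set
\[
\G(S)=\N(S)/v_1,\qquad \Gb(S)=\G(S)/t .
\]
Thus $\G^{i,n}(S)=\prb_S\{n\}/p$ for $i\leq0$, and $\Gb^{i,n}(S)$ is the cokernel of $\theta\colon\N^{i-p}\pr_S/p\to\N^i\pr_S/p$.

We make $\G(S)$ an $S$-algebra through $\G^{0,0}(S)=\prb_S/p$, and $\Gb(S)$ an $S$-algebra through $\Gb^{0,0}(S)=S/p$. The projection $\G(S)\to\Gb(S)$ is \emph{Frobenius}-semilinear for these structures. By descent, we obtain bigraded $\mathbb{E}_\infty$-$A$-algebras $\G(A)$ and $\Gb(A)$ for every admissible ring $A$. They have no cohomology in negative degrees, and there are fiber sequences
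\begin{equation}\label{eq:t}
\G^{i+1,n}(A)\xrightarrow{\ t\ }\G^{i,n}(A)\longrightarrow\Gb^{i,n}(A).
\end{equation}
\end{construction}

From now on $\F$ stands for either $\G$ or $\Gb$. We put $c=p$ in the first case and $c=1$ in the second. For a bigraded object $X$ we write $X(a,b)^{i,n}=X^{i-a,n-b}$.

\begin{lemma}\label{lem:basic}
(1) The functor $\F$ is left Kan extended from polynomial $\Z$-algebras. It therefore extends to a functor on animated rings that preserves sifted colimits.\\
(2) If $A\to A'$ is an ind-\'etale map of admissible rings, then $\F(A)\otimes_AA'\simeq\F(A')$.\\
(3) If $A$ is admissible, then $\varphi_i$ identifies $\prb_A\{i\}/p$ with the colimit of
\[
\N^i\pr_A/p\xrightarrow{\ \theta\ }\N^{i+p}\pr_A/p\xrightarrow{\ \theta\ }\cdots .
\]
(4) If $A$ is admissible with perfectoid $p$-completion, then $\F^{i,n}(A)=0$ for $i\geq p$.
\end{lemma}

\begin{proof}
For $\Gb$, statements (1) and (2) follow from (P1). By \eqref{eq:t}, $\G^{i,n}$ is a finite extension of $\prb\{n\}/p$ and of shifts of Frobenius pushforwards of the $\Gb^{j,n}$. This gives (1) and (2) for $\G$, because Frobenius pushforward commutes with \'etale base change. Statement (3) holds on $\Q$ by (P2), and in general by descent. In (4), the Nygaard filtration is the adic filtration of a generator whose $p$-th power generates $I$ modulo $p$. So multiplication by $v_1$ is onto in Nygaard degrees $\geq p$.
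\end{proof}

Over $\OO$, questions about $\F$ reduce to questions about de Rham complexes. Choose a generator $e$ of the Breuil--Kisin twist, and let $\sigma$ be the element $\xi$ placed in bidegree $(1,0)$. Then
\[
\N(\OO)=\OO^\flat[t,\sigma,e^{\pm1}]/(t\sigma-\xi),
\]
and $v_1$ is a unit multiple of $\sigma^pe^{p-1}$. Put $\kappa=\OO^\flat/\xi\cong\OO/p$. The ring $\G(\OO)$ has a finite filtration whose graded pieces are shifts of $\kappa[t,e^{\pm1}]$. Consequently the functor
\[
-\otimes_{\G(\OO)}\kappa[t,e^{\pm1}],
\]
which we call \emph{de Rham reduction}, is conservative. Let $A$ be a polynomial $\OO$-algebra. By (P3), the de Rham reductions of $\G^{i,n}(A)$ and $\Gb^{i,n}(A)$ are $\Omega^{\geq i}_{(A/p)/\kappa}$ and $\Omega^i_{(A/p)/\kappa}[-i]$. The ring $A$ acts on the first through Frobenius, and on the second in the usual way.

\begin{lemma}[K\"unneth formula]\label{lem:kunneth}
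On animated $\OO$-algebras, $\F$ takes pushouts to relative tensor products.
\end{lemma}

\begin{proof}
Since $\F$ preserves sifted colimits, it suffices to show that $\F(A)\otimes_{\F(\OO)}\F(A')\to\F(A\otimes_\OO A')$ is an equivalence for polynomial algebras $A$ and $A'$. After de Rham reduction, this is the K\"unneth formula for the Hodge filtered de Rham complex, or for its associated graded.
\end{proof}

\subsection{Weights and the affine line}\label{subsec:line}

\begin{construction}[Weights]\label{con:weights}
Let $T=\Z[\lambda^{\pm1/p^\infty}]$, and let $R$ be a $\Z[1/p]$-graded ring whose $p$-completion lies in $\Q$. A compatible system of $p$-power roots in $\prb_{R\otimes T}$ lifts uniquely to such a system in $\pr_{R\otimes T}$. For $a\in\Z[1/p]$, let $z^a\in\F^{0,0}(R\otimes T)$ be the class of the resulting lift of $\lambda^{a/p}$. The structure map $R\otimes T\to\F(R\otimes T)$ sends $\lambda^a$ to $z^{ca}$. The natural map
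\[
\F(R)\otimes\Fp[z^{\pm1/p^\infty}]\longrightarrow\F(R\otimes T)
\]
is an isomorphism. Indeed, Lemma \ref{lem:kunneth} reduces this to $R=\OO$, where the $p$-completion of $\OO\otimes T$ is perfectoid. So the coaction $R\to R\otimes T$ defines a further grading on the discrete ring $\F(R)$, which we call \emph{weight}. An element of $R$ of degree $a$ acts with weight $ca$.

Now let $M$ be a filtered colimit of free commutative monoids, with a degree homomorphism $M\to\mathbb{N}$. For $S\in\Q$, the map $S[M]\to S[M[1/p]]$ is a quasisyntomic cover, and the terms of its \v{C}ech nerve are rings $R$ as above. Totalizing gives a weight grading on $\F(S[M])$. By descent in $S$, we get a weight grading on the $A[M]$-algebra $\F(A[M])$ for every admissible ring $A$. It is functorial in $A$ and in the graded monoid $M$.
\end{construction}

On cohomology, weights are still computed by the coaction. In particular, de Rham reduction carries them to the usual grading on differential forms.

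\begin{lemma}\label{lem:line}
Let $A$ be admissible and let $f$ be a variable of degree $1$. There are equivalences of graded modules over $\Gb(A)\otimes_AA[f]$ and $\G(A)\otimes_AA[f]$ respectively, natural in $A$:
\begin{align*}
\Gb(A[f])&\simeq\Big(\Gb(A)\oplus\Gb(A)(1,0)[-1]\Big)\otimes\Fp[f],\\
\G(A[f])&\simeq\Big(\G(A)\oplus\bigoplus_{w=1}^{p-1}\Gb(A)(1,0)[-1]\oplus\G(A)(1,1)[-1]\Big)\otimes\Fp[f].
\end{align*}
In both lines the first summand maps by the unit, the summands inside the parentheses have weights $0,1,\dots,c$ in this order, and $f$ has weight $c$.
\end{lemma}

\begin{proof}
We first define maps from right to left. Let $\partial\colon\Gb(1,0)[-1]\to\G$ be the boundary map of \eqref{eq:t}, and let $df\in H^1(\Gb^{1,0}(\Z[f]))$ be the image of $\partial(f)$. In the first line we use multiplication by $1$ and by $df$.

In the second line, the summand of weight $w$ with $1\leq w\leq p-1$ maps by
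\[
\Gb(A)(1,0)[-1]\xrightarrow{\ f^w\ }\Gb(A[f])(1,0)[-1]\xrightarrow{\ \partial\ }\G(A[f]).
\]
For the last summand, consider $\beta(f)\in H^1(\prb_{\Z[f]}\{1\}/p)=H^1(\G^{0,1}(\Z[f]))$. It has weight $p$, because $\beta$ is a derivation which kills $\lambda$. The complex $\Gb^{0,1}(\Z[f])=\Fp[f]$ has no $H^1$. So $\beta(f)$ lifts to a class $\eta\in H^1(\G^{1,1}(\Z[f]))$ of weight $p$, and we use multiplication by $\eta$. All these maps are then extended $f$-linearly.

To see that the maps are equivalences, we descend along $A\to A\otimes\OO^\bullet$ and use Lemma \ref{lem:kunneth} to reduce to $A=\OO$. We then apply de Rham reduction. The first line becomes the statement that $1$ and $df$ form a basis of $\Omega^*_{\kappa[f]/\kappa}$.

In the second line, $f$ acts as $f^p$. The Hodge filtered de Rham complex of $\kappa[f]$ is the tensor product of $\kappa[f^p]$ with the direct sum of
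\[
\kappa,\qquad \big(\kappa f^w\to\kappa f^{w-1}df\big)\ \ (1\leq w\leq p-1),\qquad \kappa f^{p-1}df\,[-1].
\]
In each middle complex the differential is an isomorphism. Hence only the step $i=1$ of its Hodge filtration has cohomology, and this is spanned by $\partial(f^w)=\pm wf^{w-1}df$. Finally, (P3) shows that $\beta(f)$ reduces to a basis of the first de Rham cohomology group over $\kappa[f^p]$. As $\eta$ has weight $p$, it reduces to a unit multiple of $f^{p-1}df$. So the map is an equivalence on each summand.
\end{proof}

\subsection{Ind-principal ideals}\label{subsec:ind}

For integers $i$ and $j$, say that an admissible ring $W$ satisfies $(\ast)_{i,j}$ if
\[
H^{j-1}\big(\G^{i-1,n}(W)\big)=H^{j-1}\big(\Gb^{i-1,n}(W)\big)=0\qquad\text{for all }n.
\]

\begin{proposition}\label{prop:key}
Let $P$ be an admissible ring, with elements $f_k,h_k$ for $k\geq0$ such that $f_k=h_kf_{k+1}$. Suppose that $W=\colim_kP/f_k$, formed with derived quotients, is an admissible ring and satisfies $(\ast)_{i,j}$. Then, for all $n$, the map
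\[
H^j\big(\F^{i,n}(P)\otimes_PW\big)\longrightarrow H^j\big(\F^{i,n}(W)\big)
\]
is injective.
\end{proposition}

\begin{proof}
We pass to the universal example. Let $M_k$ be the free commutative monoid on the symbols $f_k$ and $h_0,h_1,\dots$, where $f_k$ has degree $1$ and the $h_l$ have degree $0$. Let $M$ be the colimit of the $M_k$ along $f_k\mapsto h_kf_{k+1}$. Put
\[
B=\Z[h_0,h_1,\dots],\qquad U=\Z[M]=\colim_kB[f_k].
\]
Thus $B$ is both the degree zero part of $U$ and the quotient of $U$ by its elements of positive degree. The given elements of $P$ define a map $U\to P$, and $P\otimes_UB\simeq W$.

Fix a term $S$ of $\OO^\bullet$ and write $\F_S(A)=\F(A\otimes S)$. By Lemma \ref{lem:line} and passage to the colimit, $\F_S(U)$ has weights in $\mathbb{N}$, and its part of weight zero is $\F_S(B)$. Consider the graded $\F_S(U)$-module
\[
E=\F_S(U)\otimes_UB=\colim_k\,\F_S(B[f_k])/f_k .
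\]
By Lemma \ref{lem:line} again, $E$ has only the weights $0,1,\dots,c$, and $E_0=\F_S(B)$. For $1\leq w\leq c$, the $\F_S(B)$-module $E_w$ is a sequential colimit of copies of $\F'_S(B)(1,b)[-1]$. Here $\F'$ is $\F$ or $\Gb$, and $b$ is $0$ or $1$; both depend only on $\F$ and $w$. We will not need to know the transition maps.

The submodules $E_{\geq w}$ form a finite filtration of $E$, and $\F_S(U)$ acts on its graded pieces through $\F_S(B)$. Apply the functor $\F_S(P)\otimes_{\F_S(U)}-$ to this filtration. The module $E$ becomes $\F_S(P)\otimes_PW$, and Lemma \ref{lem:kunneth} gives
\[
\F_S(P)\otimes_{\F_S(U)}\F_S(B)\simeq\F_S(W).
\]
So the fiber of $\F_S(P)\otimes_PW\to\F_S(W)$ has a finite filtration whose graded pieces are sequential colimits of copies of $\F'_S(W)(1,b)[-1]$.

The construction is natural in $S$, and the complexes that occur are uniformly bounded below. Totalizing over $\OO^\bullet$ therefore gives the same description of the fiber of $\F(P)\otimes_PW\to\F(W)$, with $\F'(W)$ in place of $\F'_S(W)$. In bidegree $(i,n)$, each graded piece has vanishing $H^j$ by $(\ast)_{i,j}$. Hence so does the fiber.
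\end{proof}

\begin{corollary}\label{cor:inj}
Let $V\to W$ be a map of admissible rings. Suppose that $W$ is the colimit of a sequence of $V$-algebras $V[X_k]/(f_k)$, with each $f_k$ monic of positive degree. If $W$ satisfies $(\ast)_{i,j}$, then $H^j(\F^{i,n}(V))\to H^j(\F^{i,n}(W))$ is injective for all $n$.
\end{corollary}

\begin{proof}
Lift the transition maps to maps $V[X_k]\to V[X_{k+1}]$, and let $P$ be the colimit. This is an admissible ring. We have $f_k=h_kf_{k+1}$ for some $h_k\in V[X_{k+1}]$. By cofinality,
\[
W\simeq\colim_kP/f_k,\qquad \F(P)\otimes_PW\simeq\colim_k\,\F(V[X_k])/f_k .
\]
By Lemma \ref{lem:line}, $\F(V)\otimes_VV[X_k]$ is a $V[X_k]$-linear direct summand of $\F(V[X_k])$. Since $f_k$ is monic of positive degree, $V$ is a $V$-linear direct summand of $V[X_k]/(f_k)$. Thus $\F(V)\to\F(V[X_k])/f_k$ is split injective for each $k$. It follows that $\F(V)\to\F(P)\otimes_PW$ is injective on cohomology, and Proposition \ref{prop:key} finishes the proof.
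\end{proof}

\section{Valuation rings and $T(1)$-localization}

We state the results in \ref{subsec:statement}, prove the basic vanishing theorem in \ref{subsec:vanishing}, and deduce $F$-smoothness in \ref{subsec:Fsmooth}. In \ref{subsec:T1} we compare with $T(1)$-local $\TC$, and in \ref{subsec:K} we pass to K-theory.

\subsection{Statement of the main theorems}\label{subsec:statement}

Let $V$ be a valuation ring of mixed characteristic $(0,p)$. By \cite[\S6.5]{GR}, the cotangent complex of an extension of valuation rings has Tor-amplitude in $[-1,0]$. Applied to $\Z_{(p)}\subset V$, this shows that $V$ is admissible.

\begin{theorem}\label{th:vanishing}
For every valuation ring $V$ of mixed characteristic $(0,p)$ and all $i,n\in\Z$, the complexes $\G^{i,n}(V)$ and $\Gb^{i,n}(V)$ lie in $\D^{\geq i-p+1}$.
\end{theorem}

\begin{theorem}\label{th:Fsmooth}
Every valuation ring is $F$-smooth.
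\end{theorem}

\begin{theorem}\label{th:BL}
Let $V$ be a henselian valuation ring of mixed characteristic $(0,p)$, let $i\in\Z$, and let $q=p^r$. The cofiber of the comparison map $\Z/q(i)(V)\to\RGet(V[1/p],\mu_q^{\otimes i})$ lies in $\D^{\geq i}$.
\end{theorem}

\begin{theorem}\label{th:Gersten}
For $V$ and $q$ as in Theorem \ref{th:BL} and $m\geq0$, the group $\K_m(V;\Z/q)$ injects into $\pi_m(L_{T(1)}\K(V)/q)$ and into $\K_m(\Frac V;\Z/q)$.
\end{theorem}

\subsection{Passage to the algebraic closure}\label{subsec:vanishing}

\begin{proof}[Proof of Theorem \ref{th:vanishing}]
We argue by induction on $i$, treating all $V$, all $n$ and both choices of $\F$ together. For $i\leq p-1$ the claim holds because there is no cohomology in negative degrees. Let $i\geq p$ and $j\leq i-p$. By the induction hypothesis, every valuation ring of mixed characteristic $(0,p)$ satisfies $(\ast)_{i,j}$.

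Suppose that $x\in H^j(\F^{i,n}(V))$ is nonzero. The ring $V$ is the filtered union of its intersections with the countable subfields of $K=\Frac V$, and $\F$ commutes with filtered colimits. So we may assume that $K$ is countable. Extend the valuation to an algebraic closure $\overline K$, and write $V_L$ for the valuation ring of an intermediate field $L$. By Zorn's lemma and compatibility with filtered colimits, there is a maximal $L$ such that $x$ has nonzero image in $H^j(\F^{i,n}(V_L))$. We claim that $L=\overline K$.

First, $V_L$ is strictly henselian. Its strict henselization is the valuation ring of an intermediate field, and is ind-\'etale and faithfully flat over $V_L$. So $x$ survives there by Lemma \ref{lem:basic}(2).

Second, the value group $\Gamma_L$ is divisible. Otherwise there are a prime $\ell$ and an element $a\in L^\times$ whose value is not in $\ell\Gamma_L$. Then $L'=L(a^{1/\ell})$ has degree $\ell$ and ramification index $\ell$. By Lemma \ref{lem:monogenic}(a) and Corollary \ref{cor:inj}, the class $x$ survives in $V_{L'}$, which contradicts maximality.

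These two properties imply that the absolute Galois group of $L$ equals its ramification subgroup, and so is a pro-$p$ group \cite[\S5.3]{EP}. In particular, every polynomial over $L$ of degree less than $p$ splits. If $L\neq\overline K$, then $L$ has an extension $L'$ of degree $p$. Its value group is $\Gamma_L$. Its residue extension is purely inseparable, and so has degree $1$ or $p$. Thus case (b) or (c) of Lemma \ref{lem:monogenic} applies, and $x$ survives in $V_{L'}$ by Corollary \ref{cor:inj}. This again contradicts maximality.

Hence $L=\overline K$. But the $p$-completion of $V_{\overline K}$ is perfectoid, so $\F^{i,n}(V_{\overline K})=0$ by Lemma \ref{lem:basic}(4). This contradicts the choice of $L$.
\end{proof}

\subsection{$F$-smoothness}\label{subsec:Fsmooth}

\begin{proof}[Proof of Theorem \ref{th:Fsmooth}]
If $p$ is invertible in $V$, there is nothing to prove. If $p=0$ in $V$, then $V$ is Cartier smooth by the theorems of Gabber--Ramero and Gabber \cite{KST,KM}, and therefore $F$-smooth \cite[\S4]{BM23}. So let $V$ have mixed characteristic.

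We check (F1). By Lemma \ref{lem:basic}(3), the complex $\cofib(\varphi_i)/p$ has an exhaustive increasing filtration with graded pieces $\Gb^{i+kp,0}(V)$ for $k\geq1$. These lie in $\D^{\geq i+1}$ by Theorem \ref{th:vanishing}. Writing $C=\fib(\varphi_i)$, we conclude that
\begin{equation}\label{eq:fib}
C/p\in\D^{\geq i+2}.
\end{equation}
This says that $p$ acts bijectively on $H^j(C)$ for $j<i+2$ and injectively on $H^{i+2}(C)$. The same then holds for every divisor $a\in V$ of $p$, so $C/a\in\D^{\geq i+2}$. Since $V$ is a valuation ring, every $V/p$-module is a filtered colimit of finite direct sums of modules $V/a$ with $a\mid p$. This proves (F1).

We check (F2). Put $J\{n\}=\lim_i\N^{\geq i}\pr_V\{n\}$. Theorem \ref{th:vanishing} gives $\lim_i\G^{i,n}(V)=0$, so
\[
v_1\colon J\{n-p+1\}/p\longrightarrow J\{n\}/p
\]
is an equivalence for all $n$. Therefore
\[
J\{n\}/p\simeq\lim_i\,\lim_k\,\N^{\geq i-kp}\pr_V\{n-k(p-1)\}/p,
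\]
where the inner limit is taken along $v_1$. For large $k$, the inner tower is the $I$-adic filtration of $\pr_V\{n\}/p$, which is complete. So $J\{n\}/p=0$. As $J\{n\}$ is $p$-complete, it vanishes.
\end{proof}

\subsection{Comparison with $T(1)$-local $\TC$}\label{subsec:T1}

Write $L^\sharp$ for the $\mathrm{arc}_p$-hypersheafification of $L_{T(1)}\TC$. We use the following result of Kim \cite[Th.~1.1 and 1.4, Constr.~3.5 and 3.12]{Kim}. The functor $L^\sharp$ has an exhaustive filtration which satisfies $\mathrm{arc}_p$-descent, with
\[
\gr^iL^\sharp(A)\simeq\RGet\big(A^\wedge_p[1/p],\Z_p(i)\big)[2i].
\]
For $S\in\Q$ we have $L^\sharp(S)=L_{T(1)}\TC(S)$, and
\[
\Fil^iL^\sharp(S)=\fib\big(\varphi-\can\colon\tau_{\geq2i}L_{T(1)}\TC^-(S)\to\tau_{\geq2i}L_{T(1)}\TP(S)\big).
\]
The graded pieces of this filtration are $(\pr_S\{i\}[1/d])^{F=1}[2i]$.

On $\Q$, the motivic filtration of $p$-complete $\TC$ is given by the same formula without $L_{T(1)}$, and its graded pieces are $\Z_p(i)[2i]$ \cite{BMS}. By descent, we get for each admissible $A$ a filtered map
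\begin{equation}\label{eq:filmap}
\Fil^\bullet\TC(A)\longrightarrow\Fil^\bullet L^\sharp(A),
\end{equation}
whose underlying map factors through $L_{T(1)}\TC(A)$. The comparison map in Theorem \ref{th:BL} is the induced map on graded pieces. Here we use that, for henselian $V$, the rings $V[1/p]$ and $V^\wedge_p[1/p]$ have the same \'etale cohomology with coefficients in $\mu_q^{\otimes i}$, by the Fujiwara--Gabber theorem \cite[\S6]{BM21}.

\begin{lemma}\label{lem:invert}
For admissible $A$, the map \eqref{eq:filmap} identifies $\gr^iL^\sharp(A)[-2i]/p$ with the colimit of
\[
\Z/p(i)(A)\xrightarrow{\ v_1\ }\Z/p(i+p-1)(A)\xrightarrow{\ v_1\ }\cdots .
\]
\end{lemma}

\begin{proof}
Both sides satisfy quasisyntomic descent, so let $A=S\in\Q$. Nygaard completion does not change either side, by \cite[Prop.~7.4.6]{BL} and \cite[Prop.~2.7]{Kim}. We have
\[
\Z/p(i)(S)=\fib\big(\varphi-\can\colon\N^{\geq i}\pr_S\{i\}/p\to\pr_S\{i\}/p\big),
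\]
and the comparison map is obtained by inverting $d$. The colimit of the targets along $v_1$ is $(\pr_S\{i\}/p)[1/d]$. Inside this module, the $k$-th source is $v_1^{-k}\N^{\geq i+k(p-1)}\pr_S\{i+k(p-1)\}/p$. For large $k$ it contains $\xi^{i-k}\pr_S\{i\}/p$, so the sources have the same colimit as the targets. Since $v_1$ is fixed by Frobenius, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:BL}]
By induction on $r$ we may take $q=p$. For $i<0$ the source vanishes and the target lies in $\D^{\geq0}$. For $i\geq0$, Lemma \ref{lem:invert} reduces us to showing, for each $m\geq0$, that the cofiber of $v_1\colon\Z/p(m)(V)\to\Z/p(m+p-1)(V)$ lies in $\D^{\geq m}$.

Put $s=m+p-1$. This cofiber is the fiber of $\varphi-\can\colon X\to\prb_V\{s\}/p$, where
\[
X=\cofib\big(v_1\colon\N^{\geq m}\pr_V\{m\}/p\to\N^{\geq s}\pr_V\{s\}/p\big).
\]
There is a fiber sequence $\G^{s+1,s}(V)\to X\to\N^s\pr_V/p$. The map $\varphi$ is the composite of $X\to\N^s\pr_V/p$ with $\varphi_s$, and the map $\can$ factors through $\G^{s,s}(V)$. These assertions are immediate on $\Q$, and hold for $V$ by descent.

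By Theorem \ref{th:vanishing} and \eqref{eq:fib}, the fiber of $\varphi$ lies in $\D^{\geq m+1}$. So $\varphi$ is bijective on $H^j$ for $j<m$. Theorem \ref{th:vanishing} also gives $\G^{s,s}(V)\in\D^{\geq m}$, so $\can$ is zero on $H^j$ for $j<m$. Hence $\varphi-\can$ is bijective on $H^j$ for $j<m$, and its fiber lies in $\D^{\geq m}$.
\end{proof}

\subsection{Gersten injectivity}\label{subsec:K}

In this subsection all spectra are taken with $\Z/q$-coefficients, and $k$ is the residue field of the henselian ring $V$. We need three known results.
\begin{itemize}
\item[(K1)] The cyclotomic trace induces an equivalence $\K(V)\simeq\K(k)\times_{\TC(k)}\TC(V)$ \cite[Th.~A]{CMM}.
\item[(K2)] The complexes $\Z/q(i)(V)$ and $\Z/q(i)(k)$ lie in $\D^{\leq i+1}$, and the map between them is an isomorphism on $H^{i+1}$ \cite[Th.~5.1 and 5.2]{AMMN}. As the motivic filtration is complete, we obtain
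\[
A_m:=\pi_m\Fil^{m+1}\TC(V)\xrightarrow{\ \sim\ }\pi_m\Fil^{m+1}\TC(k).
\]
\item[(K3)] The map $\K_m(k)\oplus A_m\to\TC_m(k)$ is an isomorphism. Indeed, $\Z/q(i)(k)$ has cohomology only in degrees $i$ and $i+1$, and the trace identifies $\K_m(k)$ with $H^m(\Z/q(m)(k))$ \cite{GL,GH,BMS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:Gersten}]
By (K2) and (K3), the map $\K_{m+1}(k)\oplus\TC_{m+1}(V)\to\TC_{m+1}(k)$ is surjective. So (K1) shows that $\K_m(V)$ injects into $\K_m(k)\oplus\TC_m(V)$.

Next consider the map
\[
\TC(V)/\Fil^{m+1}\longrightarrow L^\sharp(V)/\Fil^{m+1}
\]
induced by \eqref{eq:filmap}. Its cofiber has an exhaustive filtration with graded pieces indexed by $i\leq m$. By Theorem \ref{th:BL}, the $i$-th piece has homotopy only in degrees $\leq i$. Hence the cofiber has no $\pi_{m+1}$, and the map is injective on $\pi_m$.

Suppose that $x\in\K_m(V)$ dies in $L_{T(1)}\K(V)$. Then its trace dies in $L^\sharp(V)$, and therefore in $\TC(V)/\Fil^{m+1}$. So the trace of $x$ is the image of some $a\in A_m$. In $\TC_m(k)$, the images of $x|_k\in\K_m(k)$ and of $a$ agree. By (K3), both $x|_k$ and $a$ are zero. The first paragraph now gives $x=0$, which proves the first assertion.

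The map $L_{T(1)}\K(V)\to L_{T(1)}\K(V[1/p])$ is an equivalence \cite[Th.~1.1]{BCM}. So $\K_m(V)\to\K_m(V[1/p])$ is injective. Finally, $V[1/p]$ is a valuation ring containing $\mathbb{Q}$. By \cite{Zar} it is a filtered union of regular local rings essentially of finite type over $\mathbb{Q}$. Quillen's proof of the Gersten conjecture \cite[\S7]{Qui} applies with finite coefficients, and shows that $\K_m(V[1/p])\to\K_m(\Frac V)$ is injective.
\end{proof}

\appendix

\section{Preliminaries on extensions of prime degree}\label{app}

Results of the following kind go back to Kaplansky's work on immediate extensions \cite{Kap}, and are developed in \cite[\S6.3]{GR}. We include a proof of the form that we need, which allows value groups of any rank.

\begin{lemma}\label{lem:monogenic}
Let $(K,v)$ be a henselian valued field and let $L/K$ be an extension of prime degree $\ell$. Write $V\subset W$ for the valuation rings and $\Gamma\subset\Gamma'$ for the value groups. Assume one of the following.
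\begin{itemize}
\item[(a)] $[\Gamma':\Gamma]=\ell$.
\item[(b)] The residue extension has degree $\ell$.
\item[(c)] The value groups agree, the residue fields agree, and every polynomial over $K$ of degree less than $\ell$ splits.
\end{itemize}
Then every finite subset of $W$ lies in $V[y]$ for some $y\in W$. If $K$ is countable, then $W$ is the colimit of a sequence of $V$-algebras $V[X_k]/(f_k)$ with $f_k$ monic of positive degree.
\end{lemma}

\begin{proof}
Since $K$ is henselian, $W$ is integral over the normal domain $V$. So $V[y]=V[X]/(f)$ for the minimal polynomial $f$ of $y$, and the second assertion follows from the first.

\emph{Case (b).} Let $y\in W$ lift a generator of the residue extension. Then $v(\sum_{j<\ell}c_jy^j)=\min_jv(c_j)$ for $c_j\in K$, so $W=V[y]$.

\emph{Case (c).} Fix $u\in L\setminus K$. As the value groups and the residue fields agree, the set $\{v(u-a):a\in K\}$ has no largest element. Each nonzero element of the given finite set has the form $z=b_z\prod_i(u-a_i)$ with $b_z,a_i\in K$. Choose $a\in K$ such that $v(u-a)>v(u-a_i)$ for all the $a_i$ that occur. Choose $b\in K$ with $v(b)=v(u-a)$, and put $y=(u-a)/b\in W$. Then $v(a-a_i)=v(u-a_i)<v(b)$, and
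\[
z=\Big(b_z\prod_i(a-a_i)\Big)\prod_i\Big(1+\frac{b}{a-a_i}\,y\Big).
\]
The factors in the second product lie in $V[y]$ and are units of $W$. So the first factor lies in $V$, and $z\in V[y]$.

\emph{Case (a).} Let $\Sigma$ be the set of positive elements of $\Gamma'\setminus\Gamma$. If $v(y)\in\Sigma$, then $1,y,\dots,y^{\ell-1}$ have distinct values modulo $\Gamma$. They therefore form a basis of $L$, and
\begin{equation}\label{eq:min}
v\Big(\sum_{j<\ell}c_jy^j\Big)=\min_j\big(v(c_j)+jv(y)\big)\qquad(c_j\in K).
\end{equation}
Expanding in one such basis, we may assume that every element $z$ of the finite set has $v(z)\in\Sigma$.

Let $H$ be the set of $h\in\Gamma'$ with $|h|<\tau$ for all $\tau\in\Sigma$. Then $H\subset\Gamma$. If $h\in H$ and $\tau\in\Sigma$, then $\tau-|h|\in\Sigma$, and it follows that $H$ is a convex subgroup. Every element of $\Sigma$ has positive image in $\Gamma'/H$. Conversely, every $g\in\Gamma'$ with positive image satisfies $g\geq\tau$ for some $\tau\in\Sigma$.

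Suppose first that $\Gamma'/H$ has no least positive element. Then there is $g\in\Gamma'$ with positive image such that $\ell g<v(z)$ for all the given $z$. Choose $y$ with $v(y)\in\Sigma$ and $v(y)\leq g$. By \eqref{eq:min}, all the coefficients of each $z$ lie in $V$.

Suppose now that $\Gamma'/H$ has a least positive element. It is the image of some $\tau\in\Sigma$. Choose $y_0$ with $v(y_0)=\tau$, and expand each given element as $z=\sum_{j<\ell}c_jy_0^j$. By \eqref{eq:min} we have $v(c_j)\geq-j\tau$. If $v(c_j)$ had negative image in $\Gamma'/H$, then $v(c_j)+k\tau\in H$ for some $k$ with $1\leq k\leq j<\ell$. This would give $k\tau\in\Gamma$, which is impossible. So there is $h\in H$ with $h\geq0$ and $v(c_j)\geq-h$ for all the coefficients that occur. Take $b\in K$ with $v(b)=h$, and put $y=y_0/b$, which lies in $W$. Then
\[
z=c_0+\sum_{j\geq1}c_jb^jy^j\in V[y].\qedhere
\]
\end{proof}

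\begin{thebibliography}{AMMN}
\small
\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022).
\bibitem[BEM]{BEM} T.~Bachmann, E.~Elmanto, M.~Morrow, \emph{$\mathbb{A}^1$-invariant motivic cohomology of schemes}, preprint (2025).
\bibitem[Bha]{Bha} B.~Bhatt, \emph{Prismatic $F$-gauges}, lecture notes (2022).
\bibitem[BCM]{BCM} B.~Bhatt, D.~Clausen, A.~Mathew, \emph{Remarks on $K(1)$-local K-theory}, Selecta Math. \textbf{26} (2020).
\bibitem[BL]{BL} B.~Bhatt, J.~Lurie, \emph{Absolute prismatic cohomology}, preprint (2022).
\bibitem[BM21]{BM21} B.~Bhatt, A.~Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021).
\bibitem[BM23]{BM23} B.~Bhatt, A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi \textbf{11} (2023).
\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019).
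\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).
\bibitem[Bou23]{Bou23} T.~Bouis, \emph{Cartier smoothness in prismatic cohomology}, J. Reine Angew. Math. \textbf{805} (2023).
\bibitem[Bou24]{Bou24} T.~Bouis, \emph{Motivic cohomology of mixed characteristic schemes}, preprint (2024).
\bibitem[CMM]{CMM} D.~Clausen, A.~Mathew, M.~Morrow, \emph{K-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem[EP]{EP} A.~Engler, A.~Prestel, \emph{Valued fields}, Springer (2005).
\bibitem[GR]{GR} O.~Gabber, L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer (2003).
\bibitem[GH]{GH} T.~Geisser, L.~Hesselholt, \emph{Topological cyclic homology of schemes}, Proc. Sympos. Pure Math. \textbf{67} (1999).
\bibitem[GL]{GL} T.~Geisser, M.~Levine, \emph{The K-theory of fields in characteristic $p$}, Invent. Math. \textbf{139} (2000).
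\bibitem[Kap]{Kap} I.~Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942).
\bibitem[KM]{KM} S.~Kelly, M.~Morrow, \emph{K-theory of valuation rings}, Compos. Math. \textbf{157} (2021).
\bibitem[KST]{KST} M.~Kerz, F.~Strunk, G.~Tamme, \emph{Towards Vorst's conjecture in positive characteristic}, Compos. Math. \textbf{157} (2021).
\bibitem[Kim]{Kim} H.~Kim, \emph{Thomason filtration via $T(1)$-local $\mathrm{TC}$}, arXiv preprint (2023).
\bibitem[Qui]{Qui} D.~Quillen, \emph{Higher algebraic K-theory I}, Lecture Notes in Math. \textbf{341}, Springer (1973).
\bibitem[Zar]{Zar} O.~Zariski, \emph{Local uniformization on algebraic varieties}, Ann. of Math. \textbf{41} (1940).
\end{thebibliography}

\end{document}
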